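\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\cL}{\mathcal L}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Br}{\mathrm{Br}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}

\begin{document}

\title[Square-root cancellation for cubic $L$-functions]{Square-root cancellation in the mean values of cubic $L$-functions over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

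\begin{abstract}
We evaluate the first moment of the central values of primitive cubic $L$-functions of genus $g$ over $\F_q[T]$, in both the non-Kummer and the Kummer setting. For every fixed $q>10^6$ prime to $6$ the error term is $O(q^{(1/2+\varepsilon)g})$, essentially the square root of the size of the family. The exponents in the literature are $23/28$ and $(1+\sqrt7)/4$ respectively, and we improve both as soon as $q\ge 37$. The proof compares the family with an explicit multiple Dirichlet series, and obtains cancellation in the resulting sieve from the homology of braid groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the error term in the first moment of $L_q(1/2,\chi)$, where $\chi$ runs over the primitive cubic Dirichlet characters of $\F_q[T]$ of genus $g$. The odd prime power $q$ is fixed and $g$ tends to infinity. We treat the Kummer setting $q\equiv1\pmod 3$ and the non-Kummer setting $q\equiv2\pmod 3$ together. In each, the family has $q^{g+o(g)}$ members, and one would like to know the moment up to $O(q^{(1/2+\varepsilon)g})$.

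For quadratic characters over $\F_q[T]$, Florea \cite{Fl} obtained such an error term, and even a smaller one. Much less is known for cubic characters. Over $\mathbb Q$, Baier and Young \cite{BY} evaluated the smoothed first moment with error exponent $37/38$, and Hong \cite{Ho2} isolated a secondary term under GRH. Related Hecke families are studied by Diaconu, Ion, Pa\c sol and Popa \cite{DIPP}.

Over $\F_q[T]$, David, Florea and Lal\'in \cite{DFL} found the leading terms, with error exponent $7/8$ in the non-Kummer setting and $(1+\sqrt7)/4=0.911\ldots$ in the Kummer setting. They also predicted lower order terms of sizes $q^{5g/6}$ and $gq^{5g/6}$. In the non-Kummer setting, Hong and Fang \cite{HF} recovered the exponent $7/8$ from a double Dirichlet series. Hong \cite{Ho} then lowered it to $23/28=0.821\ldots$, which confirms the prediction in that case. We have not found an improvement of the Kummer exponent in the literature.

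We use the notation of \cite{DFL}. In particular $\zeta_q(s)=(1-q^{1-s})^{-1}$, and $\chi_3$ is a fixed cubic character of $\F_q^*$. A primitive cubic character of genus $g$ has conductor of degree $g+2$ if it is trivial on $\F_q^*$, and $g+1$ otherwise. Implied constants may depend on $q$. Our result in the non-Kummer setting, where $g$ is necessarily even, is the following.

\begin{thm}\label{thm-nK}
Let $q>10^6$ be an odd prime power with $q\equiv2\pmod3$. For even $g\ge2$,
\begin{align*}
\sum_{\substack{\chi\ \mathrm{primitive\ cubic}\\ \mathrm{genus}(\chi)=g}}L_q(1/2,\chi)
={}&\frac{\zeta_q(3/2)}{\zeta_q(3)}\mathcal A_{\mathrm{nK}}(q^{-2},q^{-3/2})\,q^{g+2}\\
&+C_{\mathrm{nK},2}\,q^{5g/6}+C_{\mathrm{nK},3}\,q^{3g/4}+O\big(g^{864}q^{g/2}\big).
\end{align*}
The first term is that of \cite[Theorem 1.1]{DFL}, the second is that of \cite[Theorem 1.1]{Ho}, and $C_{\mathrm{nK},3}$ is given by \eqref{C-nK}. The constants $C_{\mathrm{nK},i}$ depend only on $q$ and on $g$ modulo $6$.
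\end{thm}

The same error term holds in the Kummer setting.

\begin{thm}\label{thm-K}
Let $q>10^6$ be an odd prime power with $q\equiv1\pmod3$. For $g\ge1$,
\begin{align*}
\sum_{\substack{\chi\ \mathrm{primitive\ cubic}\\ \mathrm{genus}(\chi)=g,\ \chi|_{\F_q^*}=\chi_3}}L_q(1/2,\chi)
={}&(C_{\mathrm K,1}g+C_{\mathrm K,2})\,q^{g+1}+(C_{\mathrm K,3}g+C_{\mathrm K,4})\,q^{5g/6}\\
&+C_{\mathrm K,5}\,q^{3g/4}+O\big(g^{864}q^{g/2}\big).
\end{align*}
Here $C_{\mathrm K,1},C_{\mathrm K,2}$ are as in \cite[Theorem 1.2]{DFL}, and the other constants are given by \eqref{C-K34} and \eqref{C-K5}. All depend only on $q$ and on $g$ modulo $6$.
\end{thm}

The bound on $q$ is absolute, so the exponent $1/2$ is attained for fixed $q$. For smaller $q$ the proof gives an explicit exponent. For $0<t<1$ and $0<Y\le1$ put
\begin{multline}\label{rho}
\rho(t,Y)=\frac{2(1+Y)^2(1+Y^2)(1+Y+Y^2)^2}{t}\\
\times\left[\frac1{(1-t^2Y^3)^2}\left(\frac{t}{(1-t)(1-tY^2)}+\frac{1-t^5Y^6}{(1-tY)^2(1-t^3Y^6)}\right)-\frac1{1-t}-2tY\right].
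\end{multline}

\begin{thm}\label{thm-small}
Let $q\ge37$ be a prime power prime to $6$, and let $1/2<\theta<1$ satisfy $\rho(q^{-1/2},q^{1/2-\theta})<1$. Then the formulas of Theorems \ref{thm-nK} and \ref{thm-K} hold with error $O(q^{\theta g})$, for constants depending only on $q$ and on $g$ modulo $6$. One may take $\theta=4/5$ for all $q\ge37$, and $\theta=3/5$ for all $q\ge1000$.
\end{thm}

We prove nothing new for $q<37$. We do not reach the exponent $1/2$ for every $q$, and we do not claim that it is optimal.

Our argument does not use averages of Gauss sums. We view the moment as a coefficient of a series in three variables, and compare this with a model series which has modified local factors and is an explicit rational function. Series like the model were introduced by Diaconu \cite{Di}. They belong to the class that Sawin \cite{Sa} constructed from perverse sheaves, and whose functional equations and rationality were studied by Sawin and Whitehead \cite{SW}. A sieve expresses the true series through twists of the model.

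In Section \ref{sec-twist} we show that one fixed polynomial clears the poles of every twist, and that what remains is cohomology concentrated in the middle degree. Its dimension grows exponentially with the degree of the sieving modulus, so the trivial bound for the sum over the modulus falls short of the exponent $1/2$ for every fixed $q$. In Section \ref{sec-sieve} we find cancellation in that sum. The monodromy in the modulus is a triangular braiding, and we bound its homology by combining a theorem of Ellenberg, Tran and Westerland \cite{ETW} with Lyndon words.

Several ingredients have well-known sources. The vanishing in Section \ref{sec-twist} follows the argument of Beilinson's basic lemma \cite{Be}. The braid representations are of the kind studied in \cite{La,BFS,KS}. Lyndon words were applied to shuffle algebras and braided Hopf algebras by Radford, Rosso and Kharchenko, and to triangular braidings by Ufer \cite{Uf}. Braid group homology was used to bound other arithmetic sums by Ellenberg and Shusterman \cite{ES} and by Ma \cite{Ma}.

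\section{Notation and Setting}

Throughout, $q$ is prime to $6$ and polynomials are monic. A prime $P\in\F_q[T]$ has norm $p=q^{\deg P}$. We call it \emph{split} if $p\equiv1\pmod 3$ and \emph{inert} otherwise. Upper signs refer to split primes or to the Kummer setting, and lower signs to inert primes or to the non-Kummer setting. We write $\x=(x,y_1,y_2)$, $\y=(y_1,y_2)$, and $|\beta|=\beta_0+\beta_1+\beta_2$ for $\beta\in\N^3$, where $0\in\N$. As in \cite{DFL}, $\cL_q(q^{-s},\chi)=L_q(s,\chi)$, and the cubic residue symbols $\chi_F$ are defined using an isomorphism $\Omega$ from the cube roots of unity in $\C$ to those in $\overline\F_q$.

\subsection{Primitive cubic characters and their generating series}

A \emph{triple} is a triple $D=(f,F_1,F_2)$ of polynomials over $\overline\F_q$. It has a degree $d(D)\in\N^3$, and its support is the set of roots of $fF_1F_2$. Triples are multiplied componentwise, and $T^\beta=(T^{\beta_0},T^{\beta_1},T^{\beta_2})$. Let $\Fr$ raise all coefficients to the power $q$ and, in the non-Kummer setting, also exchange $F_1$ and $F_2$. We call $D$ \emph{rational} if it is fixed by $\Fr$.

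For rational $D$, let $\chi_D=\chi_{F_1}\overline{\chi_{F_2}}$ in the Kummer setting. In the non-Kummer setting $F_1\in\F_{q^2}[T]$, and we let $\chi_D$ be the restriction of $\chi_{F_1}$ to $\F_q[T]$. By \cite[Section 2.2]{DFL}, the pairs $(F_1,F_2)$ with $F_1F_2\neq1$ square-free parametrize the primitive cubic characters, and the conductor is $F_1F_2$. For rational triples with disjoint supports put
\[
\langle D,D'\rangle=\chi_D(f')\chi_{D'}(f).
\]

Fix a root of each prime $P$. A rational triple supported at $P$ is determined by its multiplicity $\beta\in\N^3$ at this root, and the only constraint is that $\beta_1=\beta_2$ if $P$ is inert. A \emph{local factor} at $P$ is a series $\phi_P=\sum\phi_P[\beta]\x^\beta$ over these $\beta$.

Let $\phi=(\phi_P)$ be a family of local factors, almost all with constant term $1$. If $D=\prod_PD_P$, with $D_P$ supported at $P$ and of multiplicity $\beta_P$, put
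\[
a_\phi(D)=\prod_P\phi_P[\beta_P]\prod_{\{P,Q\},\,P\neq Q}\langle D_P,D_Q\rangle,\qquad
Z(\phi)=\sum_{D\ \mathrm{rational}}a_\phi(D)\,\x^{d(D)}.
\]
In the non-Kummer setting we put $y_1=y_2$ in all global series. Whenever a local expression enters a global formula, its variables are to be raised to the power $\deg P$. The family of interest is
\[
S_P=\frac1{1-x}+y_1+y_2\quad(P\text{ split}),\qquad S_P=\frac1{1-x}\quad(P\text{ inert}),
\]
because
\begin{equation}\label{ZS}
Z(S)=\sum_{F_1F_2\ \text{square-free}}\cL_q(x,\chi_D)\,y_1^{\deg F_1}y_2^{\deg F_2}.
\end{equation}

\subsection{The functional equation and complete sums}

At a prime $P$ put
\[
e(\y)=\begin{cases}(1-y_1)(1-y_2)&P\text{ split},\\ 1-y_1y_2&P\text{ inert},\end{cases}
\qquad v=py_1y_2,\qquad \y'=\Big(\frac1{py_2},\frac1{py_1}\Big).
\]
In global formulas $e$, $v$ and $\y'$ have the meaning that they have at the prime $T$. Define local and global factors by
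\[
\gamma_j=\begin{cases}v&3\nmid j,\\ e(\y)/e(\y')&3\mid j,\end{cases}\qquad\qquad
\Gamma_j=\begin{cases}v&3\nmid j,\\ e(q\y)/e(q\y')&3\mid j.\end{cases}
\]
We write $\phi_{P,j}(\y)$ and $Z_j(\phi;\y)$ for the coefficients of $x^j$. In the next two lemmas, finitely many $\phi_P$ may contain negative powers of $y_1,y_2$ of bounded order. The definition of $Z(\phi)$ extends to this case without change.

\begin{lem}\label{lem-FE}
Suppose that every $\phi_{P,j}$ is a rational function and that $\phi_{P,0}=1/e$ for almost all $P$. Define $\phi'$ by $v^j\phi'_{P,j}(\y')=\gamma_j\phi_{P,j}(\y)$. Then $v^jZ_j(\phi';\y')=\Gamma_jZ_j(\phi;\y)$.
\end{lem}

\begin{proof}
A polynomial $f$ of degree $j$ contributes the Euler product $\prod_P\phi_{P,\ord_Pf}(\eta_Py_1,\overline{\eta_P}y_2)$ to $Z_j$. Here $\eta_P$ is the cubic symbol of $fP^{-\ord_Pf}$ at the chosen root of $P$, and $\eta_P=1$ if $P$ is inert. Let $\psi$ be the primitive character inducing $\chi_f$ (over $\F_{q^2}$ in the non-Kummer setting), and let $n$ be the degree of its conductor. By cubic reciprocity,
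\[
\Lambda_f(\y):=\prod_{3\mid\ord_Pf}e(\eta_Py_1,\overline{\eta_P}y_2)^{-1}
=\begin{cases}\cL_q(y_1,\psi)\cL_q(y_2,\overline\psi)&\text{(Kummer)},\\ \cL_{q^2}(y_1y_2,\psi)&\text{(non-Kummer)}.\end{cases}
\]
The character $\psi$ is even exactly when $3\mid j$. We claim that the functional equation \cite[Lemma 2.3]{DFL} gives
\begin{equation}\label{Lambda}
\Gamma_j\Lambda_f(\y)=v^n\Lambda_f(\y').
\end{equation}
In the Kummer setting the two root numbers cancel. In the non-Kummer setting $\psi$ and $\overline\psi$ have the same $L$-function, by Galois conjugation. Moreover, the cubic Gauss sum over $\F_{q^2}$ of a square-free $h\in\F_q[T]$ equals $q^{\deg h}$ \cite[Lemma 4.4]{DFL}, so the root number is $1$ by \cite[Corollary 2.4]{DFL}. If $f$ is a cube, then $\Lambda_f=1/e(q\y)$ and \eqref{Lambda} is immediate.

The contribution of $f$ differs from $\Lambda_f$ in finitely many factors. Multiplying \eqref{Lambda} by the relations defining $\phi'$ at those primes proves the lemma.
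\end{proof}

Put $\res(\phi_P)=\frac13(1-\frac1p)\sum_{\eta^3=1}\phi_P(1/p,\eta y_1,\overline\eta y_2)$.

\begin{lem}\label{lem-complete}
Suppose that the coefficient of each $y_1^ay_2^b$ in each $\phi_P$ is a polynomial in $x$, plus a multiple of $1/(1-x)$ if $a\equiv b\pmod3$. Suppose also that $\phi_P$ is a power series with $\phi_P(x,0,0)=1/(1-x)$ for almost all $P$. Then the coefficient of $y_1^ay_2^b$ in
\[
Z(\phi)-\frac1{1-qx}\prod_P\res(\phi_P)
\]
is a polynomial in $x$. If each local coefficient has degree less than its $a+b$, as a rational function of $x$, then the same holds for this polynomial.
\end{lem}

\begin{proof}
Fix $(F_1,F_2)$, and let $\psi$ be the primitive character inducing $\chi_D$. The sum over $f$ is an Euler product, equal to $\cL_q(x,\psi)$ times a polynomial. The degree of $\cL_q(x,\psi)$ is one less than that of the conductor, also when $\psi$ is trivial. Adding the local degrees gives the last assertion. There is a pole only if $\psi$ is trivial, that is, if $\beta_1\equiv\beta_2\pmod3$ at every prime. In that case all the symbols equal $1$, and the residue at $x=1/q$ can be read from the Euler product.
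\end{proof}

\subsection{A model series}

We define the model local factor by
\begin{equation}\label{M}
M_P=\frac1{e(p^2x^3y_1^3,\,p^2x^3y_2^3)}\left(\frac{x}{(1-x)(1-pxy_1y_2)}+\frac{1\mp p^2(xy_1y_2)^3}{e(\y)\big(1-(pxy_1y_2)^3\big)}\right).
\end{equation}
Let $\mathcal S$ be the disjoint union of the following two families of monomials, with indices in $\N$:
\begin{align*}
&x^i(pxy_1y_2)^j(p^2x^3y_1^3)^a(p^2x^3y_2^3)^b &&(i\ge1),\\
&(pxy_1y_2)^{3j}(p^2x^3)^ny_1^ay_2^b &&(n\le\lfloor a/3\rfloor+\lfloor b/3\rfloor).
\end{align*}
We write $s\in\mathcal S$ as $p^{\nu(s)}\x^{\beta(s)}$. Exchanging $a$ and $b$ is an involution of $\mathcal S$. Summing geometric series shows that $M_P$ is the sum of all $s\in\mathcal S$ if $P$ is split, and the sum of the fixed points of the involution if $P$ is inert.

Let $\mathcal B$ be $\mathcal S$ with $y_1$, $y_2$ and the $x^i$ $(i\ge0)$ removed. We call its elements \emph{labels}. They describe $M_P-S_P$ in the same way. By inspection, $3\mid\beta_0(\beta_1-\beta_2)$ on $\mathcal S$, and
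\begin{equation}\label{dom}
2\nu(s)\le|\beta(s)|-2\quad\text{if }|\beta(s)|\ge2,\qquad\qquad \beta_1(s)+\beta_2(s)\ge2\quad\text{if }s\in\mathcal B.
\end{equation}
Exactly six labels give equality in the first inequality:
\begin{equation}\label{six}
y_1^2,\quad y_2^2,\quad y_1y_2,\quad px^2y_1y_2,\quad p^2x^3y_1^3,\quad p^2x^3y_2^3.
\end{equation}

\begin{lem}\label{lem-M}
The following hold with $p$ regarded as a parameter.
\begin{itemize}
\item[(i)] $M'_P=M_P$. Moreover $M_{P,j}$ for $3\nmid j$, and $eM_{P,j}$ for $3\mid j$, are polynomials.
\item[(ii)] $M_P$ satisfies all the hypotheses of Lemma \ref{lem-complete}, including the one on degrees.
\item[(iii)] $\res(M_P)=\big((1-y_1y_2)\,e(y_1^3,y_2^3)\big)^{-1}$.
\end{itemize}
\end{lem}

\begin{proof}
The first factor in \eqref{M} is a series in $x^3$ invariant under $(x,\y)\mapsto(vx,\y')$. For (i) it therefore suffices to consider the bracket. Its coefficient of $x^j$ is $1+v+\dots+v^{j-1}$ if $3\nmid j$. If $3\mid j$, it is
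\[
\frac1{e(\y)}\Big(\sum_{0\le i\le j}v^i\pm\frac1p\sum_{0<i<j}v^i-(y_1+y_2)\sum_{0\le i<j}v^i\Big),
\]
where the last term is absent for inert $P$. The substitution $\y\mapsto\y'=\y/v$ inverts $v$, and (i) follows.

For (ii), note that every monomial $\x^\beta$ of $(1-x)M_P$ has $\beta_0\le\beta_1+\beta_2$. Only the first term of \eqref{M} produces a pole in $x$, and its monomials have $\beta_1\equiv\beta_2\pmod3$.

For (iii), put $y=y_1y_2$. The average of $1/e(\eta y_1,\overline\eta y_2)$ is $(1+y+y^2)/e(y_1^3,y_2^3)$. Hence $1-1/p$ times the average of the bracket at $x=1/p$ is
\[
\frac1{1-y}\left(\frac1p+\frac{(1-1/p)(1\mp y^3/p)}{e(y_1^3,y_2^3)}\right)=\frac{e(y_1^3/p,y_2^3/p)}{(1-y)\,e(y_1^3,y_2^3)}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop-model}
The series $Z(M)$ is obtained from $M_T$ on replacing $(p,\x)$ by $(1/q,q\x)$:
\begin{equation}\label{ZM}
Z(M)=\frac1{e(q^4x^3y_1^3,\,q^4x^3y_2^3)}\left(\frac{qx}{(1-qx)(1-q^2xy_1y_2)}+\frac{1\mp q^7(xy_1y_2)^3}{e(q\y)\big(1-(q^2xy_1y_2)^3\big)}\right).
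\end{equation}
\end{prop}

\begin{proof}
By Lemmas \ref{lem-complete} and \ref{lem-M}(ii), the coefficient of $y_1^ay_2^b$ on each side is a multiple of $1/(1-qx)$ plus a polynomial of degree less than $a+b$. The multiples agree, since by Lemma \ref{lem-M}(iii) both are generated by $\big((1-qy_1y_2)e(qy_1^3,qy_2^3)\big)^{-1}$. So the coefficient of $x^j$ in the difference of the two sides contains only monomials of degree greater than $j$ in $\y$.

Let $Q$ be this coefficient, multiplied by $e(q\y)$ if $3\mid j$. It is a polynomial, by Lemma \ref{lem-M}(i) and because $\Lambda_f$ is a polynomial unless $f$ is a cube. Lemmas \ref{lem-FE} and \ref{lem-M}(i) give $Q(\y)=v^{j'}Q(\y')$ with $j'\in\{j-1,j\}$. This relation exchanges the degrees $n$ and $2j'-n$, which cannot both exceed $j$. Hence $Q=0$.
\end{proof}

In particular $\Delta Z(M)$ is a polynomial, where
\begin{equation}\label{Delta}
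\Delta=(1-q^3x^3)\;e(q^3y_1^3,q^3y_2^3)\;e(q^4x^3y_1^3,q^4x^3y_2^3)\;\big(1-(q^2xy_1y_2)^3\big).
\end{equation}
It will be important that $\Delta$ involves only the cubes of the variables.

\section{Twists of the model series}\label{sec-twist}

Let $H\subset\overline\F_q^*$ be finite and Galois stable, and let $B$ be a rational triple with support in $H$. Let $\phi$ be a local factor at $T$, and let $a$ be the coefficient attached to the family with $\phi$ at $T$ and $M_P$ elsewhere. Put
\[
Z(\phi;H,B)=\sum_{D\ \text{prime to}\ H}a(D)\langle D,B\rangle\,\x^{d(D)}.
\]
In the non-Kummer setting, sums of traces over degrees are restricted to degrees whose last two entries agree. The goal of this section is the following formula.

\begin{prop}\label{prop-twist}
Let $\phi$ be a polynomial. There is a polynomial $\sum_\lambda n_\lambda\x^\lambda$, independent of $H$ and $B$, such that
\[
\Delta Z(\phi;H,B)=\sum_\lambda n_\lambda\x^\lambda\,\langle T^\lambda,B\rangle\sum_d\tr\big(\Fr\mid V_d(H,B,\lambda)\big)\x^d,
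\]
where $V_d$ is the complex defined in \eqref{V}. The right side is a polynomial.
\end{prop}

We use $\overline{\mathbb Q}_\ell$-sheaves, with $\overline{\mathbb Q}_\ell\cong\C$. Besides the trace formula, duality and the K\"unneth formula, we need the following facts \cite{BBD,De}.
\begin{itemize}
\item A perverse sheaf on an affine variety has $H^i=0$ for $i>0$ and $H^i_c=0$ for $i<0$ (Artin). For an affine open immersion $j$, the functors $j_!$ and $Rj_*$ preserve perversity.
\item If a complex has weights $\le c$, then its $H^i_c$ has weights $\le c+i$ (Deligne). Intermediate extension preserves purity, and a mixed perverse sheaf has a weight filtration.
\item Suppose that a complex on affine space is equivariant for an action of $\Gm$ contracting the space to a point $i$. Then $R\Gamma=i^*$ and $R\Gamma_c=i^!$ (contraction).
\end{itemize}

\subsection{The work of Sawin}

For $U\subset\PP^1$, let $X_d(U)=\prod_i\mathrm{Sym}^{d_i}U$. Thus $X_d=X_d(\A^1)$ is the affine space of triples of degree $d$. We call $T^d$ its origin. If $r$ is an invertible function with $r\circ\Fr=r^{\pm q}$, the cover $z^3=r$, with Frobenius $z\mapsto z^{\pm q}$, defines a Kummer sheaf with trace function $\Omega^{-1}(r^{(\pm q-1)/3})$.

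For $r=\Res(F_1,f)/\Res(F_2,f)$ we get a sheaf $\cL$ on an open subset of $X_d$, with trace function $\chi_D(f)$. Likewise $\langle D,D'\rangle$ is the trace function of a Kummer sheaf on pairs with disjoint supports. We denote its restriction to $D'=B$ by $\cL_B$. Following \cite{Sa}, put
\[
K_d=j_{!*}\big(\cL[|d|]\big)[-|d|],
\]
which is pure of weight $0$ on $X_d$.

The multiplication map $X_d\times X_{d'}\to X_{d+d'}$ is \'etale on pairs with disjoint supports. There it pulls $K_{d+d'}$ back to $K_d\boxtimes K_{d'}$ twisted by the Kummer sheaf of $\langle D,D'\rangle$, since this is true generically. We call this property \emph{factorization}. Also, $K_d$ is invariant under translation, and equivariant for the scaling of all roots by $z^3$, $z\in\Gm$.

The proof of the next lemma is Sawin's uniqueness argument, which applies equally to the twisted Frobenius.

\begin{lem}\label{lem-IC}
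The trace function of $K_d$ is $a_M$.
\end{lem}

\begin{proof}
We use induction on $|d|$, for all $q$ and both choices of $\Omega$ at once. The case $|d|\le1$ is clear, so let $|d|\ge2$. By factorization the two functions agree at every triple whose support has at least two points. Here the symbols between conjugate roots of a single prime play no role, because $3\mid\beta_0(\beta_1-\beta_2)$ on $\mathcal S$. Only the $q$ translates of the origin remain.

Let $\Pi=\bigoplus_{\beta(s)=d}\overline{\mathbb Q}_\ell(-\nu(s))$, where in the non-Kummer setting $\Fr$ also permutes the summands by the involution. Let $\delta$ be the class of the stalk of $K_d$ at the origin minus the class of $\Pi$. Let $\overline\delta$ be the same class for the other choice of $\Omega$.

By duality and contraction, $R\Gamma_c(X_d,K_d)$ is the dual of the stalk for that other choice, twisted by $(-|d|)$ and shifted by $2|d|$. By Proposition \ref{prop-model}, the coefficient of $\x^d$ in $Z(M)$ is the trace on $\Pi^\vee(-|d|)$. Subtracting, over all finite extensions of $\F_q$, gives
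\[
\delta(-1)=\overline\delta{}^{\,\vee}(-|d|).
\]
The stalk of $K_d$ is constant along the line of translates of the origin. The support condition for intermediate extensions thus places it in degrees $\le|d|-2$, and hence in weights $\le|d|-2$. The weights of $\Pi$ satisfy the same bound, by \eqref{dom}. So the left side has weights $\le|d|$ and the right side has weights $\ge|d|+2$. Therefore $\delta=0$.
\end{proof}

We will compute dimensions over $\C$, by the usual specialization argument (compare \cite[Section 6.1]{BBD} and \cite[Section 6.3]{SW}). Over the Witt ring of $\overline\F_q$, stratify $\A^n$ by the hyperplanes $t_i=t_j$ and $t_i=0$. Blowing up gives the strata, and the projections between them, compactifications with relative normal crossings boundary. Lisse sheaves on the strata are tame along this boundary by Abhyankar's lemma. Hence the class of complexes that are lisse along the strata is stable under $j_!$, $Rj_*$, truncation, $j_{!*}$, and under $\pi^*$ and $R\pi_!$ for coordinate projections $\pi$. These operations commute with passage to the fibres over the Witt ring. After ordering the roots, every complex whose dimension we need is built from Kummer sheaves by these operations, and one returns to unordered roots by taking isotypic parts for symmetric groups. So all these dimensions are the same as over $\C$.

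\subsection{Cohomology with mixed supports}

Let $j\colon X_d(\Gm)\to X_d$ be the inclusion, and put
\begin{equation}\label{V}
\nabla_{\lambda,d}=Rj_*(K_d\otimes\cL_{T^\lambda}),\qquad
V_d(H,B,\lambda)=R\Gamma_c\big(X_d(\A^1\setminus H),\nabla_{\lambda,d}\otimes\cL_B\big).
\end{equation}
These depend on $\lambda$ only modulo $3$. Let
\[
\mathcal H(\x)=(1+x)(1+y_1)(1+y_2)(1+xy_1y_2)(1+xy_1+x^2y_1^2)(1+xy_2+x^2y_2^2).
\]
This polynomial has degree $14$, and $\mathcal H(1,1,1)=144$.

\begin{lem}\label{lem-V}
The complex $V_d(H,B,\lambda)$ is concentrated in degree $|d|$, and
\[
\sum_{d\in\N^3}\dim V_d(H,B,\lambda)\,\x^d=\mathcal H(\x)^{\#H}.
\]
\end{lem}

\begin{proof}
Extend $K_d\otimes\cL_{T^\lambda B}$ from $X_d(\Gm\setminus H)$ to $X_d(\PP^1)$, by $Rj_*$ across the triples meeting $0$ and by zero across those meeting $H\cup\{\infty\}$. By factorization the complex is \'etale locally an external product, up to a lisse twist, and the two operations act on different factors. So they commute, and
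\begin{equation}\label{V2}
V_d=R\Gamma\big(X_d(\PP^1\setminus\{0\}),\mathcal N\big),
\end{equation}
where $\mathcal N$ is the extension by zero. The varieties in \eqref{V} and \eqref{V2} are affine, and both complexes become perverse after a shift by $|d|$. Artin's theorem gives the first assertion.

Now work over $\C$. Join the points of $H$ to $\infty$ by arcs that avoid $0$ and meet only at $\infty$, and let $G$ be their union. The disc $\PP^1\setminus\{0\}$ can be shrunk into any neighbourhood of $G$ by an isotopy of embeddings fixing $G$. This preserves the stratification by multiplicities, so restriction to $X_d(G)$ does not change \eqref{V2}. The complex $\mathcal N$ vanishes at triples meeting an endpoint of an arc, and the Kummer sheaves that link different arcs or marked points are trivial on the open arcs. Factorization therefore gives
\begin{equation}\label{tensor}
\bigoplus_dV_d\cong A^{\otimes\#H},\qquad A=\bigoplus_dA_d,\qquad A_d=R\Gamma_c(X_d(\R),K_d).
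\end{equation}
The case $\#H=1$ shows that $A_d$ lies in degree $|d|$.

Let $E(\x)$ be the generating series of the Euler characteristics of the stalks of the $K_d$ at the origin. By Lemma \ref{lem-IC}, it is the split factor \eqref{M} at $p=1$. The identity
\[
x(1-y_1)(1-y_2)+(1-x)(1-xy_1y_2)=(1-xy_1)(1-xy_2)
\]
gives $E(\x)=1/\mathcal H(-\x)$. The triples in $X_d(\R)$ with $n$ support points and a given sequence of multiplicities form an $n$-cell. Hence the Euler characteristics of the $A_d$ are generated by $\sum_n(-1)^n(E-1)^n=\mathcal H(-\x)$, as required.
\end{proof}

\begin{lem}\label{lem-weights}
There is a constant $c$ such that $\nabla_{\lambda,d}$ has weights $\le c$ for all $\lambda$ and $d$.
\end{lem}

\begin{proof}
We may work over $\F_{q^2}$. Choose $c$ that works for the finitely many cases with $|d|\le14$, and use induction for $|d|>14$. Away from the origin, $\nabla_{\lambda,d}$ is \'etale locally a Kummer twist of some $\nabla_{\lambda,d'}\boxtimes K_{d-d'}$ with $|d'|<|d|$. So the quotient of the perverse sheaf $\nabla_{\lambda,d}[|d|]$ by its part of weight $\le c+|d|$ is supported at the origin. By Artin's theorem, the stalk of this quotient is a quotient of $H^{|d|}(X_d(\Gm),K_d\otimes\cL_{T^\lambda})$. We show that this group vanishes.

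Its dual is $H^0_c(X_d(\Gm),\mathcal F)$, where $\mathcal F$ is $K_d\otimes\cL_{T^\lambda}[|d|]$ for the other choice of $\Omega$. Let $j_1$ be the inclusion of the triples prime to $T-1$. As $\mathcal F$ is simple and has full support, it is a perverse subsheaf of $Rj_{1*}j_1^*\mathcal F$. By Artin's theorem, $H^0_c(\mathcal F)$ injects into $H^0_c(Rj_{1*}j_1^*\mathcal F)$. After a translation the latter is a group $V_d$ with $\#H=1$. It vanishes by Lemma \ref{lem-V}, since $|d|>\deg\mathcal H$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-twist}}

Let $\mathcal P_\lambda=\langle T^\lambda,B\rangle\sum_d\tr(\Fr\mid V_d(H,B,\lambda))\x^d$. It is a polynomial by Lemma \ref{lem-V}. We first show that, for any local factor $\phi$,
\begin{equation}\label{cousin}
Z(\phi;\emptyset,1)=\sum_\lambda z_\lambda\x^\lambda\quad\Longrightarrow\quad Z(\phi;H,B)=\sum_\lambda z_\lambda\x^\lambda\,\mathcal P_\lambda.
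\end{equation}
By linearity we may take $\phi=\x^\beta$. By Lemma \ref{lem-IC}, $D\mapsto a(T^\beta D)$ is then the trace function of $\mathcal M_d=j_!(K_d\otimes\cL_{T^\beta})$.

Stratify $X_d$ by the multiplicity $\alpha$ at $0$. The strata are the images of the maps $i_\alpha\colon X_{d-\alpha}(\Gm)\to X_d$, $D\mapsto T^\alpha D$, and $\mathcal M_d$ is an iterated extension of the complexes $Ri_{\alpha*}i_\alpha^!\mathcal M_d$. Factorization and contraction give
\[
i_\alpha^!\mathcal M_d=R\Gamma_c(X_\alpha,\mathcal M_\alpha)\otimes K_{d-\alpha}\otimes\cL_{T^{\beta+\alpha}}.
\]
The first factor has trace $z_{\beta+\alpha}$. The direct image of the remaining factors is $\nabla_{\beta+\alpha,d-\alpha}$, placed on the closed subvariety $T^\alpha X_{d-\alpha}$. Now tensor with $\cL_B$, apply $R\Gamma_c(X_d(\A^1\setminus H),\cdot)$, take traces, and multiply by $\langle T^\beta,B\rangle\x^{\beta+d}$. Strata that are not fixed by $\Fr$ contribute no trace, and \eqref{cousin} follows.

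Since $\mathcal P_\lambda$ depends only on $\lambda$ modulo $3$, and $\Delta$ involves only cubes, \eqref{cousin} remains true with $\Delta Z$ in place of $Z$ on both sides. It remains to see that $\Delta Z(\x^\beta;\emptyset,1)$ is a polynomial. By translation,
\[
Z(\x^\beta;\emptyset,1)=\x^\beta Z\big(M_T;\{1\},(T-1)^\beta\big).
\]
Apply \eqref{cousin} to the right side, and recall that $\Delta Z(M_T;\emptyset,1)=\Delta Z(M)$ is a polynomial. \qed

\section{Averages of the twisted series}\label{sec-sieve}

Put $t=q^{-1/2}$ and $N=(1-x^3)\Delta Z(S)$. All three theorems will follow from the next estimate.

\begin{prop}\label{prop-main}
If $0<Y<1$ and $\rho(t,Y)<1$, then the power series $N$ converges absolutely for $|x|\le t$ and $|y_1|,|y_2|\le tY$. If $\rho(t,1)<1$, then $N\ll(1-Y)^{-864}$ there, uniformly in $Y$.
\end{prop}

Comparing \eqref{rho} with \eqref{M}, we see that
\begin{equation}\label{rho2}
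\rho(t,Y)=\mathcal H(1,Y,Y)\sum_{s\in\mathcal B}t^{|\beta(s)|-2\nu(s)-1}\,Y^{\beta_1(s)+\beta_2(s)}.
\end{equation}
By \eqref{dom} this increases with $t$ and with $Y$. So $\rho(q^{-1/2},q^{1/2-\theta})$ decreases with $q$, for fixed $\theta\ge1/2$. From \eqref{rho}, its values to two decimal places are
\begin{equation}\label{numbers}
0.85,\quad0.71,\quad0.87\qquad\text{at}\qquad(q,\theta)=(37,\tfrac45),\quad(10^3,\tfrac35),\quad(10^6,\tfrac12).
\end{equation}

\subsection{Setup and sieving}

A \emph{labelled set} $\mathbf H$ is a finite set $H\subset\Gm$ with a label $s_h\in\mathcal B$ at each point. Let $B$ be the triple with multiplicity $\beta(s_h)$ at $h$, and let $\nu(\mathbf H)=\sum_h\nu(s_h)$. The map $\Fr$ acts on the points and, in the non-Kummer setting, also applies the involution to the labels. For rational $\mathbf H$, let $\mu(H)$ be the M\"obius function of $\prod_h(T-h)$, and let $\epsilon(\mathbf H)=\prod_{\{P,Q\}}\langle B_P,B_Q\rangle$, the product being over pairs of distinct primes.

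Writing $S_P=M_P-(M_P-S_P)$ at every prime other than $T$ and expanding, we get
\begin{equation}\label{sieve}
Z(S)=\sum_{\mathbf H\ \mathrm{rational}}\mu(H)\,\epsilon(\mathbf H)\,q^{\nu(\mathbf H)}\x^{d(B)}Z(S_T;H,B).
\end{equation}
Multiplying the local factor at $T$ by $1-x^3$ multiplies the global series by $1-x^3$, and $(1-x^3)S_T$ is a polynomial. By Proposition \ref{prop-twist}, $N$ is therefore a finite linear combination of the series $\x^\lambda N_\lambda$, where
\begin{equation}\label{Nlambda}
N_\lambda=\sum_{\mathbf H\ \mathrm{rational}}\ \sum_d\mu(H)\,\epsilon(\mathbf H)\langle T^\lambda,B\rangle\,q^{\nu(\mathbf H)}\tr\big(\Fr\mid V_d(H,B,\lambda)\big)\,\x^{d(B)+d}.
\end{equation}

Fix $\lambda$. The labelled sets with given $k=\#H$, $\nu(\mathbf H)$ and $d(B)$ form a finite \'etale cover $C$ of the configuration space $\Conf_k(\Gm)$. The function $\epsilon(\mathbf H)$ comes from the Kummer sheaf of
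\[
\prod_{h\ne h'}(h-h')^{(\beta_1(s_h)-\beta_2(s_h))\beta_0(s_{h'})},
\]
since pairs of conjugate points again contribute $1$. The function $(-1)^k\mu(H)$ comes from the sign character. So $(-1)^k\mu(H)\epsilon(\mathbf H)\langle T^\lambda,B\rangle$ is the trace function of a rank one sheaf $\mathcal E$ of finite order on $C$.

Form $\mathcal E\otimes\nabla_{\lambda,d}\otimes\cL_B$ on the space of pairs $(\mathbf H,D)$ with $D$ prime to $H$, and take its direct image with compact supports to $C$. By Lemmas \ref{lem-V} and \ref{lem-weights}, the result is a single sheaf $\mathcal G_d$ in degree $|d|$, with stalks $\mathcal E\otimes V_d(H,B,\lambda)$ and weights $\le|d|+c$. By the trace formula and Deligne's theorem, the terms of \eqref{Nlambda} belonging to $C$ and $d$ have a sum of absolute value at most
\begin{equation}\label{deligne}
q^{\nu(\mathbf H)}\,\big|\x^{d(B)+d}\big|\sum_iq^{(i+|d|+c)/2}\dim H^i_c(C,\mathcal G_d).
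\end{equation}
We bound these dimensions over $\C$. Let $\mathcal G$ be the local system on $\Conf_k(\C^*)$ which is the sum of the direct images of the $\mathcal G_d$, over all $C$ and $d$.

\subsection{The monodromy}

A braiding on a vector space $W$ is an automorphism $\sigma$ of $W\otimes W$ whose actions on adjacent factors define representations of the braid groups $\Br_k$ on $W^{\otimes k}$. Suppose that $W$ has a basis whose elements have integer \emph{heights}. We call $\sigma$ \emph{triangular} if it preserves the total height and, for basis vectors $w_1,w_2$,
\begin{equation}\label{tri}
\sigma(w_1\otimes w_2)=\xi(w_1,w_2)\,w_2\otimes w_1+(\text{terms whose first factor is lower than }w_2),
\end{equation}
with $\xi(w_1,w_2)\in\C^*$. Here lower means of strictly smaller height.

\begin{lem}\label{lem-monodromy}
Let $W=\bigoplus_{s\in\mathcal B}A$, and give each copy of $A_d$ the height $|d|$. There is a triangular braiding on $W$ such that the restriction of $\mathcal G$ to $\Conf_k(\C\setminus\R_{\le0})$ is the representation $W^{\otimes k}$ of $\Br_k$. The braiding exchanges the two labels and preserves the sum of the two degrees $d$.
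\end{lem}

\begin{proof}
Take $H=\{1,\dots,k\}$ as base point, with vertical rays pointing upwards as arcs. Trivialize the Kummer sheaves that link different rays, or a ray and the point $0$, by the principal cube root on the right half-plane. Then \eqref{tensor} identifies the fibre of $\mathcal G$ with $W^{\otimes k}$.

The $i$th generator of $\Br_k$ is realized by an isotopy supported in the closed disc
\[
\Sigma=\{z:|\mathrm{Re}\,z-i-\tfrac12|\le1,\ \mathrm{Im}\,z\ge-1\}\cup\{\infty\}.
\]
Restrict \eqref{V2} to the triples supported on the union of $\Sigma$ and the other rays. The trivializations that link $\Sigma$ to the other rays and to $0$ persist during the isotopy. By factorization the generator thus acts only on the factors $i$ and $i+1$, by an operator $\sigma$ independent of $i$ and $k$. The sheaf $\mathcal E$ contributes a scalar depending only on the two labels. It remains to prove \eqref{tri}.

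Let the right point pass above the left one. It carries its vertical ray along, and we call the final position of this closed ray $J$. The other point ends with two arcs: its transported ray $I'$ and its new vertical ray $I$. The operator $\sigma$ compares the two identifications of $\bigoplus_dR\Gamma(X_d(\Sigma),\mathcal N)$ with $A\otimes A$ given by restriction to $J\cup I'$ and to $J\cup I$.

For each $n$, consider the open set of triples having at most $n$ points on $J$, counted with multiplicity. Filter $\mathcal N$ by its extensions by zero from these open sets. The shrinking isotopies in the proof of Lemma \ref{lem-V} fix $J$, so both restrictions are isomorphisms on every step of the filtration. On $A\otimes A$, the $n$th step consists of the tensors whose factor on $J$ has height at most $n$.

A graded piece is a sum of terms $A_{d'}\otimes R\Gamma(X_{d''}(\Sigma),\mathcal N')$. Here $d'$ is the degree of the part of the triple on $J$, and $\mathcal N'$ is a Kummer twist of $K_{d''}$, extended by zero across $J$ and across the other marked point. The linking sheaf between the two factors is trivial because $\Sigma\setminus J$ is simply connected. The second factor does not change if $J$ is collapsed to a point. Now $\Sigma/J$ is a closed disc, in which $I$ and $I'$ join the same interior point to the same boundary point. They are therefore isotopic. Since $K_{d''}$ has only scalar automorphisms, the two identifications of the second factor with $A_{d''}$ differ by a nonzero scalar. This proves \eqref{tri}.
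\end{proof}

\subsection{Upper bounds for the homology of braid groups}

Suppose that each basis vector $w$ of $W$ also has a \emph{mass} $m(w)>0$. Extend $m$ multiplicatively to words in the basis, and suppose that $\sigma$ preserves it. For a space graded by mass, let $\dim_m$ be the sum of the masses of a homogeneous basis. Order the basis by height, breaking ties arbitrarily, and order words lexicographically. A \emph{Lyndon word} is a nonempty word that is strictly smaller than its nontrivial rotations.

\begin{lem}\label{lem-braid}
Let $W$ be finite dimensional with a triangular braiding. Let $\tau\ge1$, and suppose that $\tau m(w)<1$ for every basis vector $w$. Then
\[
\sum_{n,j\ge0}\tau^{n-j}\dim_mH_j(\Br_n,W^{\otimes n})\le\prod_{L\ \mathrm{Lyndon}}\frac{1+\tau m(L)}{1-\tau m(L)}.
\]
\end{lem}

\begin{proof}
The quantum shuffle algebra of a braided space has the words as a basis. The product of two words is the sum, over all their shuffles, of the corresponding positive braid applied to their concatenation. By \cite[Theorem 1.3]{ETW},
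\[
H_j(\Br_n,W^{\otimes n})\cong\Ext^{n-j,n}_{\mathfrak A}(\C,\C),
\]
where $\mathfrak A$ is the quantum shuffle algebra of $W^*$ with the negative of the dual braiding, and the second index is the word length. The isomorphism respects masses. The dual braiding is again triangular, because $\sigma$ preserves the total height.

In a shuffle, move the letters of the second word to the left one at a time. By \eqref{tri}, either a letter arrives unchanged and leaves the letters it has passed unchanged, or it arrives lower. The letters to its left are not touched again. So each shuffle gives the shuffled word, multiplied by a product of values of $\xi$, plus smaller words. Shuffling is strictly increasing in each word, among words of a given length. Hence the lexicographic order in each length is a multiplicative filtration of $\mathfrak A$. By the spectral sequence of the filtered bar complex, it suffices to bound $\Ext$ of $\mathrm{gr}\,\mathfrak A$, in which only the largest shuffle survives.

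Every word is uniquely a nonincreasing product of Lyndon words. Radford's theorem \cite[Theorem 6.1]{Re} says that the ordinary shuffle product of these factors is the word itself, multiplied by the factorials of their multiplicities, plus smaller words. It follows that the largest shuffle of two words is found by sorting their Lyndon factors, and that it arises only by interleaving whole factors.

Thus $\mathrm{gr}\,\mathfrak A$ is a tensor product, twisted by a bicharacter, of one algebra for each Lyndon word $L$. This algebra has basis $L^a$, $a\ge0$, and product
\[
L^a\cdot L^b=\binom{a+b}{a}_{\xi_L}L^{a+b},
\]
with a Gaussian binomial coefficient at some $\xi_L\in\C^*$. It is $\C[z_1]/(z_1^r)\otimes\C[z_2]$, with $z_1=L$ and $z_2=L^r$, if $\xi_L$ has finite order $r\ge2$. Otherwise it is $\C[z_1]$. The twisting does not affect the dimensions of $\Ext$.

With $m=m(L)$, the factor belonging to $L$ in $\sum_i\tau^i\dim_m\Ext^i$ is therefore
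\[
\frac{(1+\tau m)(1+\tau m^r)}{1-\tau^2m^r}\qquad\text{or}\qquad1+\tau m.
\]
Both are at most $(1+\tau m)/(1-\tau m)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-main}}

Take $\x=(t,tY,tY)$. Give a basis vector $w$ of $A_d$ with label $s$ the mass
\[
m(w)=q^{\nu(s)+(1+|d|)/2}\,\x^{\beta(s)+d}=t^{|\beta(s)|-2\nu(s)-1}\,Y^{\beta_1(s)+\beta_2(s)+d_1+d_2}.
\]
By \eqref{rho2} the masses have sum $\rho=\rho(t,Y)$, and by \eqref{dom} we have $\sqrt q\,m(w)\le Y^2$. By \eqref{deligne}, the sum of the absolute values of the terms of the power series $N_\lambda$ is at most
\[
q^{c/2}\sum_{k,i}q^{(i-k)/2}\dim_mH^i_c\big(\Conf_k(\C^*),\mathcal G\big).
\]

Stratify $\Conf_k(\C^*)$ by the number $k-n$ of points on the negative real axis. The stratum is $\R^{k-n}\times\Conf_n(\C\setminus\R_{\le0})$, and its fundamental group is conjugate to the standard subgroup $\Br_n$ of $\Br_k$. By Lemma \ref{lem-monodromy} and Poincar\'e duality, its $H^i_c$ is
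\[
W^{\otimes(k-n)}\otimes H_j(\Br_n,W^{\otimes n}),\qquad i-k=n-j.
\]
Apply Lemma \ref{lem-braid} with $\tau=\sqrt q$ to each finite set of labels, and pass to the limit. We obtain the bound
\[
\frac{q^{c/2}}{1-\rho}\prod_{L\ \mathrm{Lyndon}}\frac{1+\sqrt q\,m(L)}{1-\sqrt q\,m(L)}.
\]
The product converges, since $\sum_Lm(L)\le\sum_{n\ge1}\rho^n$.

The labels \eqref{six} give $6\cdot144=864$ words of length one, each with a factor at most $2/(1-Y)$. All other Lyndon words have $\sqrt q\,m(L)\le t$. If $\rho(t,1)<1$, their product is bounded independently of $Y$. \qed

\subsection{The residues for $|y_1|=|y_2|=q^{-3/4}$}

This subsection is needed only to evaluate the constants $C_{\mathrm{nK},3}$ and $C_{\mathrm K,5}$. At a prime $P$, put $\kappa=1/(p^2y_1y_2)$ and
\[
R_P(\phi_P)=\frac13\Big(1-\frac1p\Big)(1-\kappa)\,e\big((y_1')^3,(y_2')^3\big)\sum_{\eta^3=1}\sum_{j\ge0}\kappa^j\,(\gamma_j\phi_{P,j})(\eta y_1,\overline\eta y_2).
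\]
By Lemma \ref{lem-M}, this is $\res(\phi_P')/\res(M_P)$ evaluated at $\y'$, and $R_P(M_P)=1$. Let $\mathcal R(u)=\prod_PR_P(S_P)$ at $\y=(u,u)$. The product has the same value at $(\eta u,\overline\eta u)$ for $\eta^3=1$.

\begin{lem}\label{lem-residue}
Let $q\ge1000$ and $u^6=q^{-9/2}$. Then $\mathcal R(u)$ converges absolutely and is not zero, and $\Delta Z(S)=\mathcal R(u)\,\Delta Z(M)$ at $\x=(t,u,u)$. In the Kummer setting the same holds at $(t,\eta u,\overline\eta u)$.
\end{lem}

\begin{proof}
At these points $|\kappa|=p^{-1/2}$, $|y_i'|=p^{-1/4}$ and $|\gamma_j|\le2$. By \eqref{M} and \eqref{dom}, the value of $M_P-S_P$ at $(p^{-1/2},p^{-3/4},p^{-3/4})$ is at most $7p^{-3/2}$. Hence $|R_P(S_P)-1|\le20p^{-3/2}$, which gives the first assertion.

Let $\phi$ be a family that has a monomial at $T$ and at finitely many other primes, and $M_P$ elsewhere. Put $x'=qxy_1y_2$. Lemma \ref{lem-FE} gives $Z(\phi)=\sum_j\Gamma_j^{-1}Z_j(\phi';\y')(x')^j$, and likewise for $M$. Expand
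\[
Z(\phi)-Z(M)\prod_PR_P(\phi_P)
\]
as a Laurent series in $\y'$. By Lemma \ref{lem-complete}, each coefficient is a polynomial in $x'$. After multiplication by $\Delta$, each coefficient therefore vanishes at $(qx')^3=1$. By Proposition \ref{prop-twist} this product is a polynomial in $x'$ whose coefficients are rational in $\y'$. So
\[
\Delta Z(\phi)=\Delta Z(M)\prod_PR_P(\phi_P)\qquad\text{when }(q^2xy_1y_2)^3=1.
\]
Insert this in \eqref{sieve}, multiplied by $(1-x^3)\Delta$ and grouped by $\#H$. The grouped series converges to $N$ at our points, by \eqref{numbers} and the proof of Proposition \ref{prop-main}. As $R_P$ is linear, and $\kappa^3=x^3$ at the prime $T$, we get
\[
N=(1-x^3)\,\Delta Z(M)\,R_T(S_T)\prod_{P\ne T}\big(1-R_P(M_P-S_P)\big).
\]
This is the claim.
\end{proof}

\section{The non-Kummer setting}

We prove Theorem \ref{thm-nK} and the corresponding case of Theorem \ref{thm-small}. By \eqref{ZS}, the moment is the coefficient of $u^{g+2}$ in $Z(S)(t,u,u)$. By \eqref{Delta},
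\[
Z(S)(t,u,u)=\frac{N(t,u,u)}{(1-t^3)(1-q^{3/2})(1-q^6u^6)(1-q^5u^6)(1-q^{9/2}u^6)}.
\]
Write the coefficient as an integral over a small circle, and move the contour to $|u|=tY$, as Proposition \ref{prop-main} allows.

For Theorem \ref{thm-small} take $Y=q^{1/2-\theta}$, increased slightly if the circle meets a pole. The new integral is $O(q^{\theta g})$, and \eqref{numbers} gives the stated values of $\theta$. If $q>10^6$, then $\rho(t,1)<1$ by \eqref{numbers}. For large $g$ we take $Y=1-1/g$, and the new integral is
\[
\ll(1-Y)^{-864}(tY)^{-g}\ll g^{864}q^{g/2}.
\]

The poles are at most simple, and lie at $u^6=q^{-6}$, $q^{-5}$ and $q^{-9/2}$. They contribute multiples of $q^g$, $q^{5g/6}$ and $q^{3g/4}$ with coefficients depending on $g$ modulo $6$. Such an expansion is unique, so its first two terms are those of \cite[Theorem 1.1]{DFL} and \cite[Theorem 1.1]{Ho}. For the third, put $u^2=\zeta q^{-3/2}$. Lemma \ref{lem-residue} and \eqref{ZM} give, for $q\ge1000$,
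\begin{equation}\label{C-nK}
C_{\mathrm{nK},3}=\frac{q^{3/2}}{3(1-\sqrt q)}\sum_{\zeta^3=1}\left(\frac{\sqrt q\,(1+\zeta+\zeta^2)}{1-\sqrt q}+\frac{1+q}{1-\zeta\sqrt q}\right)\mathcal R(\zeta^2q^{-3/4})\,\zeta^{-g/2-1}.
\end{equation}
Since $\mathcal R$ does not vanish at these points, this is nonzero for at least one class of even $g$. \qed

\section{The Kummer setting}

We prove Theorem \ref{thm-K} and the remaining case of Theorem \ref{thm-small}. The character $\chi_{F_1}\overline{\chi_{F_2}}$ restricts to $\chi_3$ exactly when $\deg F_1-\deg F_2\equiv1\pmod3$. So the moment is the coefficient of $u^{g+1}$ in
\[
\mathcal Z(u)=\frac13\sum_{\eta^3=1}\overline\eta\,Z(S)(t,\eta u,\overline\eta u)
=\frac{\frac13\sum_\eta\overline\eta\,N(t,\eta u,\overline\eta u)}{(1-t^3)(1-q^{3/2})(1-q^3u^3)^2(1-q^{5/2}u^3)^2(1-q^{9/2}u^6)}.
\]
We move the contour as in the previous section, and obtain the same error terms.

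The poles at $u^3=q^{-3}$ are at most double, and by uniqueness they give the main term of \cite[Theorem 1.2]{DFL}. The poles at $u^3=q^{-5/2}$ are also at most double, and give
\begin{equation}\label{C-K34}
(C_{\mathrm K,3}\,g+C_{\mathrm K,4})\,q^{5g/6}=-\sum_{u_0^3=q^{-5/2}}\ \operatorname*{Res}_{u=u_0}\frac{\mathcal Z(u)}{u^{g+2}}.
\end{equation}
This expresses the two constants through the absolutely convergent series $N$ and its first derivatives. We have not evaluated them in closed form.

Finally, the terms of \eqref{ZM} with $d_1-d_2\equiv1\pmod3$, evaluated at $(t,u,u)$, have the sum
\[
\frac{qu\,(1-q^{11/2}u^6)}{(1-qu)(1-q^3u^3)(1-q^{5/2}u^3)^2(1-q^{9/2}u^6)}.
\]
By Lemma \ref{lem-residue}, for $q\ge1000$ the last six poles contribute
\begin{equation}\label{C-K5}
C_{\mathrm K,5}\,q^{3g/4}=\frac{q(1-q)}6\sum_{u^6=q^{-9/2}}\frac{\mathcal R(u)\,u^{-g}}{(1-qu)(1-q^3u^3)(1-q^{5/2}u^3)^2}.
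\end{equation}
This is again nonzero for at least one class of $g$ modulo $6$. \qed

\end{document}
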